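\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\h}{\mathfrak h}
\newcommand{\g}{\mathfrak g}
\newcommand{\ab}{\mathfrak a}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}

\begin{document}

\title[Quasi-Abelian nilflows and Weyl sums]{Equidistribution of quasi-Abelian nilflows\\ and Weyl sums beyond the exponent $1/k(k-1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every orbit of a Diophantine nilflow on a $k$-step quasi-Abelian nilmanifold equidistributes at polynomial speed, with exponent $2/k^2-O(k^{-3})$ or $1/(\tau+1)$, whichever is smaller. Here $\tau$ is the Diophantine exponent, and the second value cannot be improved in general. The first value is asymptotically three times the exponent obtained by Flaminio and Forni for almost every orbit, and twice the best exponent known for every orbit. The proof rests on a new bound for Weyl sums of degree $k$, which improves the exponent $1/k(k-1)$ for all $k\ge6$ and asymptotically doubles it. We obtain it by applying Vinogradov's mean value theorem to the restrictions of a polynomial to short arithmetic progressions, and by showing that few of these restrictions are close to one another.
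\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

This paper concerns the speed of unique ergodicity of nilflows on quasi-Abelian nilmanifolds, and the closely related problem of bounding Weyl sums. Green and Tao \cite{GT} showed that all orbits of a Diophantine nilflow equidistribute at some polynomial speed (see also Leng \cite{Leng}). Flaminio and Forni \cite{FF14} found, in the quasi-Abelian case and for almost every orbit, an exponent which is inversely quadratic in the step. Their method was extended to other nilmanifolds by Kim \cite{Kim}. We give an exponent which holds for every orbit, and which goes beyond what is provided by the known consequences of the main conjecture in Vinogradov's mean value theorem.

Let $G$ be a connected, simply connected nilpotent Lie group of step $k\ge3$ on $n+1$ generators. We assume that $G$ is \emph{quasi-Abelian}, that is, its Lie algebra has an Abelian ideal of codimension one. Let $\Gamma$ be a lattice in $G$ and let $M=\Gamma\backslash G$. A nilflow $\phi^t(x)=x\exp(tX)$ on $M$ projects to a linear flow on $\T^{n+1}$, whose frequency vector we write as $(1,\omega)$. Let $\|\cdot\|$ be the distance to the nearest integer. We write $\omega\in DC_n(\tau)$, where $\tau\ge 1$, if there is $c>0$ such that
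\[
\|m\cdot\omega\|\ge c\,|m|^{-\tau}\qquad\text{for all } m\in\Z^n\setminus\{0\}.
\]
Our exponents are
\[
\rho_k=\frac{2k-1}{k(k+1)^2},\qquad
\sigma_k=\max\Big\{\frac1{k(k-1)},\ \frac{2(k-50)}{k^2(k+1)}\Big\},
\]
both of which are $2/k^2-O(k^{-3})$, and
\[
\delta(k,\tau)=\max\Big\{\min\Big(\rho_k,\frac1{(k+1)(\tau+1)}\Big),\ \min\Big(\sigma_k,\frac1{\tau+1}\Big)\Big\}.
\]

\begin{theorem}\label{thm:main}
Let $(\phi^t)$ be a nilflow on a $k$-step quasi-Abelian nilmanifold $M$, with $\omega\in DC_n(\tau)$, and let $r=\dim M$. For every $\eps>0$ there is a constant $C_\eps$ such that, for every $f\in C^r(M)$ of zero average, every $x\in M$ and every $T\ge1$,
\[
\Big|\frac1T\int_0^Tf\circ\phi^t(x)\,dt\Big|\le C_\eps\,T^{-\delta(k,\tau)+\eps}\,\|f\|_{C^r}.
\]
\end{theorem}

Theorem 1.1 of \cite{FF14} assumes that $\omega$ lies in a class $D_n(\nu)$ with $\nu\le k/2$, and gives the exponent $\frac{2}{3(k+2n-2)(k-1)}$ for almost every $x$. That assumption implies $\omega\in DC_n(nk/2)$ (Lemma~\ref{lem:DC}). Theorem~\ref{thm:main} therefore contains it, with a strictly larger exponent for all $k$ and $n$. For $n=1$ and $\nu\le k/2$, the exponent $\frac2{3k(k-1)}$ is replaced by at least $\frac2{(k+1)(k+2)}$. For $n=1$ and $\tau+1\ge1/\sigma_k$ our exponent is optimal (Proposition~\ref{prop:sharp}).

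The theorem is derived from an estimate for Weyl sums. Let $e(z)=\exp(2\pi iz)$. For an integer $N\geq 1$ and a real polynomial $P(x)=\sum_{i=0}^k\alpha_ix^i$, set
\[
W(P)=\max_{I}\Big|\sum_{x\in I\cap\Z}e(P(x))\Big|,
\]
where $I$ runs over the subintervals of $[1,N]$. For $1\le j\le k$ define the \emph{heights}
\[
\h_j(P)=\min_{q\in\Z,\ q\ge1}\ \max\big\{q,\ N^j\|q\alpha_j\|,\dots,N^k\|q\alpha_k\|\big\}.
\]

\begin{theorem}\label{thm:weyl}
Let $k\ge2$ and $\eps>0$. For every real polynomial $P$ of degree at most $k$,
\begin{align}
W(P)&\ll_{k,\eps}N^{1+\eps}\big(N^{-\rho_k}+\h_k(P)^{-\frac1{k(k+1)}}\big),\label{eq:A}\\
W(P)&\ll_{k,\eps}N^{1+\eps}\big(N^{-\sigma_k}+\h_1(P)^{-\frac1k}\big).\label{eq:B}
\end{align}
\end{theorem}

If $|\alpha_k-a/q|\le q^{-2}$ with $(a,q)=1$, then $\h_1(P)\ge\h_k(P)\ge\frac12\min(q,N^k/q)$, because $\|q'\alpha_k\|\ge1/(2q)$ for $1\le q'\le q/2$. For example, \eqref{eq:A} gives $W(P)\ll N^{1-\rho_k+\eps}$ whenever $N^2\le q\le N^{k-2}$.

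\begin{corollary}\label{cor:weyl}
If $\alpha_k\in DC_1(\tau)$, then $W(P)\ll N^{1-\delta(k,\tau)+\eps}$, uniformly in $\alpha_0,\dots,\alpha_{k-1}$.
\end{corollary}

Let us compare these bounds with earlier ones. The main conjecture in Vinogradov's mean value theorem, proved by Bourgain, Demeter and Guth \cite{BDG} and by Wooley \cite{Wo16a,Wo19}, yields
\[
W(P)\ll N^{1+\eps}\big(q^{-1}+N^{-1}+qN^{-k}\big)^{\frac1{k(k-1)}};
\]
see \cite[Theorem 5]{Bo}. A dynamical approach to savings of comparable size, for filiform nilflows, is proposed in \cite{FF23}. Baker \cite{Ba16} proved an inverse theorem of the form \eqref{eq:B} with $\frac1{2k(k-1)}$ in place of $\sigma_k$, and Hu \cite{Hu} recently reached $\frac1{k(k-1)}$. To our knowledge, for $k\ge6$ this was the largest exponent known for a prescribed leading coefficient and arbitrary lower coefficients; see the survey in \cite[\S1.1]{Hu}. For nilflows it gives $\min\{\frac1{k(k-1)},\frac1{\tau+1}\}$. Theorem~\ref{thm:main} improves this value for every $k\ge6$ when $\tau\le k-3$. For $k\ge103$ it improves it in the whole range $\tau+1<k(k-1)$. Larger exponents are known if null sets of coefficients may be discarded \cite{Wo16b,CS}, and for some special phases, such as the sextic monomial \cite{HB}.

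Our bounds fall short of the conjectured ones, in which $\sigma_k$ is replaced by $1/k$ (compare \cite[Chapter 3]{Mon}). They give nothing new for $k\le5$, where Weyl differencing is stronger, and we do not treat general nilmanifolds.

\medskip
Vinogradov's method turns one large Weyl sum into $N$ large sums by translating the variable, and the mean value theorem limits the number of essentially different large sums. We use instead all the polynomials $h\mapsto P(b+ah)$, summed over $h\le H$, with $|b|\le N$ and $a\le N/H$. For $H=N^{O(1/k)}$ there are nearly $N^2$ of them, and this accounts for the factor two. The use of the whole affine group goes back to Mordell's work on complete sums \cite{Mor}, and shifts by products are a classical device of Vinogradov and Burgess. Another refinement of the passage from mean values to individual sums can be found in \cite{Wo95}.

The difficulty is to show that these polynomials are essentially different modulo one. The Diophantine condition does not separate their leading coefficients $\alpha_ka^k$ when $a$ is much larger than $H$. We show instead that a given pair of steps $a,a'$ allows essentially only one coincidence. A second one would force a very good rational approximation to $\alpha_ka^{k-1}$. If this happens for nearly all $a$, then by changing the prime factors of $a$ one at a time we find that all these approximations come from a single approximation to $\alpha_k$. This proves \eqref{eq:A}. For \eqref{eq:B} we repeat the argument on the lower coefficients. A commutation identity in the affine group prevents the denominators from accumulating.

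Section~\ref{sec:nil} reduces ergodic integrals to Weyl sums. Section~\ref{sec:apriori} bounds a Weyl sum by a number of coincidences, and Section~\ref{sec:coinc}, which contains the main new arguments, estimates that number. Theorem~\ref{thm:weyl} is proved in Section~\ref{sec:weyl}. Theorem~\ref{thm:main} and the optimality statement are proved in Section~\ref{sec:erg}.

\section{Quasi-Abelian nilflows and Weyl sums}\label{sec:nil}

In this section we compare the two Diophantine conditions, and we describe the return map of a quasi-Abelian nilflow. The description is classical; compare \cite[\S2]{FF14}.

\subsection{Diophantine conditions}
For $\nu\ge1$, the class $D_n(\nu)$ of \cite{FF14} consists of vectors $\omega$ for which there is $C>0$ such that, for all integers $N\ge1$ and all $\varrho>0$,
\begin{equation}\label{eq:Dn}
\#\{r\in\Z:\ 0<|r|\le N,\ \max_i\|r\omega_i\|\le\varrho\}\le C\max\{N^{1-1/\nu},N\varrho^n\}.
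\end{equation}

\begin{lemma}\label{lem:DC}
We have $D_n(\nu)\subset DC_n(n\nu)$.
\end{lemma}

\begin{proof}
Fix an integer $K>(2n+2)(C+1)$. For $m\neq0$, with sup norm $|m|$, put $\varrho=1/(K|m|)$ and $N=\lceil\varrho^{-n\nu}\rceil$. Then $N\varrho^n\ge N^{1-1/\nu}\ge1$. Suppose that $\|m\cdot\omega\|\le1/(KN)$, and divide $\T^n$ into cubes of side $\varrho$. The cubes which contain a point $r\omega$ with $1\le r\le N$ lie in the set $\{y:\|m\cdot y\|\le(n+1)/K\}$, which has measure $(2n+2)/K$. So one cube contains $r\omega$ for more than $(C+1)N\varrho^n$ of these $r$. Taking differences contradicts \eqref{eq:Dn}. Hence $\|m\cdot\omega\|>1/(KN)\gg|m|^{-n\nu}$.
\end{proof}

\subsection{Return maps}
Let $\g$ be the Lie algebra of $G$ and $\ab$ its Abelian ideal of codimension one. Since $k\ge3$, the ideal $\ab$ is the centraliser of $[\g,\g]$, so it is rational with respect to $\Gamma$. Thus $\Lambda=\log(\Gamma\cap\exp\ab)$ is a lattice in $\ab$, and the image of $\Gamma$ in $G/\exp\ab\simeq\R$ is infinite cyclic \cite[Chapter 5]{CG}.

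Call a linear form $\ell$ on $\g$ \emph{integral} if it vanishes on $[\g,\g]$ and $\ell(\log\Gamma)\subset\Z$. The condition $\omega\in DC_n(\tau)$ gives
\begin{equation}\label{eq:ell}
|\ell(X)|\gg|\ell|^{-\tau}\qquad\text{for all integral }\ell\ne0.
\end{equation}
In particular $X\notin\ab$. Multiplying $X$ by a positive constant affects neither \eqref{eq:ell} nor the conclusion of Theorem~\ref{thm:main}. So we may assume that $\exp X=\gamma\exp w$, where $w\in\ab$ and $\gamma\in\Gamma$ generates $\Gamma$ modulo $\exp\Lambda$. The torus $\ab/\Lambda$, embedded in $M$ by $s\mapsto\Gamma\exp s$, is then a global section with return time one. The return map is
\[
\Phi(s)=s+Vs+w,\qquad V=(\operatorname{Ad}(\gamma^{-1})-\operatorname{Id})|_{\ab}.
\]
We have $V\Lambda\subset\Lambda$, $V^k=0$ and $V\ab=[\g,\g]$. Let $\Lambda^*\subset\ab^*$ be the dual lattice.

\begin{lemma}\label{lem:return}
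For every $\chi\in\Lambda^*\setminus\{0\}$ and $s\in\ab$, the sequence $\chi(\Phi^ls)$ is a polynomial in $l$ of some degree $d\in[1,k]$. Its leading coefficient satisfies $\|q\alpha_d\|\gg(q|\chi|)^{-\tau}$ for all $q\ge1$, uniformly in $\chi$ and $s$.
\end{lemma}

\begin{proof}
Let $d$ be the least integer with $\chi\circ V^d=0$, and put $\chi'=\chi\circ V^{d-1}\ne0$. Then
\[
\chi(\Phi^ls)=\sum_{j=0}^{d-1}\Big[\binom lj\chi(V^js)+\binom l{j+1}\chi(V^jw)\Big],
\]
so $\alpha_d=\chi'(w)/d!$. Let $p$ be an integer nearest to $q\chi'(w)$. Extend $q\chi'$ to a form $\ell$ on $\g$ by $\ell(\log\gamma)=-p$. As $\ell$ vanishes on $V\ab=[\g,\g]$, the map $\ell\circ\log$ is a homomorphism. Hence $\ell$ is integral and $\ell(X)=q\chi'(w)-p$. Since $|\ell|\ll q|\chi|$ and $d!\,\|q\alpha_d\|\ge\|q\chi'(w)\|$, the claim follows from \eqref{eq:ell}.
\end{proof}

\section{A priori bounds on Weyl sums}\label{sec:apriori}

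In this section we put the standard tools of Vinogradov's method in the form that we need.

In Sections \ref{sec:apriori}--\ref{sec:weyl}, polynomials have degree at most $k$, where $k\ge2$, and $[F]_i$ is the coefficient of degree $i$ of $F$. We put $\kappa=k(k+1)$ and $\h_{k+1}=1$. Implied constants may depend on $k$, on fixed exponents such as $\eps$, and on the implied constants in the hypotheses. We assume that $N$ is large in terms of the same data.

We say that $q$ \emph{realises} $\h_j(P)$ if it attains the minimum in the definition. In that case, if $r_i$ is an integer nearest to $q\alpha_i$, then
\begin{equation}\label{eq:gcd}
\gcd(q,r_j,\dots,r_k)=1,
\end{equation}
since division by a common factor would lower the height.

\subsection{Differences and major arcs}

\begin{lemma}\label{lem:tri}
There are integers $n_{il}$, depending only on $k$, such that over any commutative ring the difference $F^t(x)=F(x+t)-F(x)$ satisfies
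\[
k!\,t\,[F]_i=\sum_{l=i-1}^{k-1}n_{il}\,t^{\,l-i+1}[F^t]_l\qquad(1\le i\le k).
\]
\end{lemma}

\begin{proof}
We have $i\,t[F]_i=[F^t]_{i-1}-\sum_{u>i}\binom u{i-1}t^{u-i}\cdot t[F]_u$. Multiply by $k!/i!$. Descending induction on $i$ shows that $\frac{k!}{(i-1)!}\,t[F]_i$ has an expression of the required form.
\end{proof}

The next lemma is a variant of Baker's \cite[Lemma 4.6]{Ba86}. Its proof uses the following facts, in which $I\subset[0,N]$ is an interval and $\psi$ is a real polynomial.
\begin{enumerate}
\item[(i)] If $R\in\Z[x]$ and $\gcd(q,[R]_1,\dots,[R]_k)=1$, then $\sum_{x=1}^qe(R(x)/q)\ll q^{1-1/k+\eps}$.
\item[(ii)] $\int_Ie(\psi(x))\,dx\ll N\max\{1,N|[\psi]_1|,\dots,N^k|[\psi]_k|\}^{-1/k}$.
\item[(iii)] If $|\psi'|\le C$ on $I$, with $C$ an integer, then
\[
\sum_{x\in I\cap\Z}e(\psi(x))=\sum_{|u|\le C}\int_Ie(\psi(x)-ux)\,dx+O_C(1).
\]
\item[(iv)] If $\|\psi'\|\ge\lambda>0$ on $I$, then $\sum_{x\in I\cap\Z}e(\psi(x))\ll1/\lambda$.
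\end{enumerate}
See \cite[Theorems 7.1 and 7.3, Lemma 4.2]{Va} and \cite[Theorem 2.1]{GK}. For (iii) and (iv), split $I$ into at most $k$ intervals on which $\psi'$ is monotone.

\begin{lemma}\label{lem:major}
If $\h_2(P)\ll N$, then $W(P)\ll N^{1+\eps}\h_1(P)^{-1/k}$ for every $\eps>0$.
\end{lemma}

\begin{proof}
Let $q$ realise $\h_2(P)$ and write $P=R/q+\beta$, where $[R]_i$ is an integer nearest to $q\alpha_i$. Then $q\ll N$, $\h_1(P)\ll N$, and $|\beta'|\le C/q$ on $[0,N]$ for some $C\ll1$. On the integers we expand
\[
e(R(x)/q)=\sum_{-q/2<v\le q/2}c_v\,e(vx/q).
\]
By \eqref{eq:gcd} and (i), $c_v\ll q^{-1/k+\eps}$ for every $v$. It remains to sum $c_v\,e(\beta(x)+vx/q)$ over $x\in I$ and over $v$.

If $|v|>2C$, then $\|\beta'+v/q\|\ge|v|/(2q)$. By (iv), these $v$ contribute $O(q^{1-1/k+2\eps})$ in total, which is acceptable. For each of the $O(1)$ other values of $v$, (iii) reduces the sum over $x$ to $O(1)$ integrals, with a bounded error. Their phases have the form $\psi=P-\tilde R/q$ with $\tilde R\in\Z[x]$. By the definition of the height, $q\max\{1,N|[\psi]_1|,\dots,N^k|[\psi]_k|\}\ge\h_1(P)$. By (ii), $c_v$ times such an integral is $O(N^{1+\eps}\h_1(P)^{-1/k})$.
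\end{proof}

\subsection{Averages over progressions}
Fix an integer $H\in[1,N]$ and put
\[
A=N/H,\qquad P_{a,b}(h)=P(b+ah).
\]

\begin{definition}
Let $\cA$ be a set of integers in $[1,A]$. A \emph{coincidence} for $\cA$ is a quadruple of integers $(a,b,a',b')$, with $a,a'\in\cA$ and $|b|,|b'|\le N$, such that
\[
\big\|[P_{a,b}-P_{a',b'}]_i\big\|\le H^{-i}\qquad(1\le i\le k).
\]
We denote the number of coincidences by $\cN(\cA)$.
\end{definition}

Our only deep input is the mean value theorem \cite{BDG,Wo16a,Wo19}: for every $d\ge1$,
\begin{equation}\label{eq:vmvt}
\int_{\T^d}\Big|\sum_{h=1}^He(\theta_1h+\dots+\theta_dh^d)\Big|^{d(d+1)}d\theta\ll_{d,\eps}H^{d(d+1)/2+\eps}.
\end{equation}

\begin{lemma}\label{lem:mean}
For every non-empty $\cA$ and every $\eps>0$,
\[
\Big(\frac{W(P)}N\Big)^{\kappa}\ll N^\eps\,\frac{\cN(\cA)}{(|\cA|\,N)^2}.
\]
If $\cA=\{1\}$, the same holds with $k(k-1)$ in place of $\kappa$.
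\end{lemma}

\begin{proof}
For $\theta\in\T^k$, let $S(\theta)$ be the maximum of $|\sum_{h\in I}e(\theta_1h+\dots+\theta_kh^k)|$ over intervals $I\subset[1,H]$. By Fourier inversion,
\[
S(\theta)\le\int_0^1\Big|\sum_{h=1}^He(zh+\theta_1h+\dots+\theta_kh^k)\Big|\min(H,\|z\|^{-1})\,dz.
\]
Minkowski's inequality and \eqref{eq:vmvt} give $\int S^\kappa\ll H^{\kappa/2+\eps}$. Divide $\T^k$ into $H^{\kappa/2}$ boxes $B$ with sides $H^{-1},\dots,H^{-k}$, and put $S_B=\sup_BS$. By partial summation, $S_B\ll\inf_BS$. Hence $\sum_BS_B^\kappa\ll H^{\kappa+\eps}$.

For every interval $I\subset[1,N]$ and every $a\in\cA$ we have, since $aH\le N$,
\[
H\sum_{x\in I\cap\Z}e(P(x))=\sum_{|b|\le N}\ \sum_{\substack{1\le h\le H\\ b+ah\in I}}e(P_{a,b}(h)).
\]
Let $n_B$ be the number of pairs $(a,b)$ for which $([P_{a,b}]_i)_{i=1}^k$ lies in $B$. Then $\sum n_B\ll|\cA|N$ and $\sum n_B^2\le\cN(\cA)$. Summing over $a$ and applying H\"older's inequality, we get
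\[
|\cA|\,H\,W(P)\le\sum_Bn_BS_B\le\Big(\sum_Bn_B\Big)^{1-2/\kappa}\Big(\sum_Bn_B^2\Big)^{1/\kappa}\Big(\sum_BS_B^\kappa\Big)^{1/\kappa}.
\]
This proves the first claim. If $\cA=\{1\}$, then $\theta_k=\alpha_k$ is fixed, and we argue in the same way on $\T^{k-1}$. Indeed \eqref{eq:vmvt} with $d=k-1$ remains true when the weights $e(\alpha_kh^k)$ are inserted, as one sees by expanding the even power.
\end{proof}

Translations alone give the following statement. Together with Lemma~\ref{lem:major}, it is the inverse theorem of Hu \cite{Hu}.

\begin{lemma}\label{lem:transl}
If $W(P)\gg N^{1-\mu}$ for a fixed $\mu<\frac1{k(k-1)}$, then $\h_2(P)\ll N$.
\end{lemma}

\begin{proof}
Take $H=N$ and $\cA=\{1\}$. Lemma~\ref{lem:mean} gives $\cN(\cA)>2N+1$, so there is a coincidence with $t=b-b'\ne0$. For $l\ge1$, the coefficient of $h^l$ in $P^t(b'+h)$ is within $N^{-l}$ of an integer. Translating by $-b'$, we get $\|[P^t]_l\|\ll N^{-l}$. By Lemma~\ref{lem:tri}, $\|k!\,t\alpha_i\|\ll N^{1-i}$ for $2\le i\le k$.
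\end{proof}

\section{Coincidence estimates}\label{sec:coinc}

In this section we show that a polynomial with a large Weyl sum has small heights. Throughout the section $\eps>0$ is fixed, and we assume that
\begin{equation}\label{eq:standing}
A\ge N^\eps\qquad\text{and}\qquad\Big(\frac{W(P)}N\Big)^\kappa\ge\frac{N^\eps}{AN}.
\end{equation}

\subsection{Pairs of coincidences}

\begin{definition}
Consider two coincidences for $\cA$ with the same steps,
\begin{equation}\label{eq:pair}
c=(a,b,a',b'),\qquad\tilde c=(a,b+\Delta,a',b'+\Delta').
\end{equation}
We call $m=a\Delta'-a'\Delta$ a \emph{determinant} of $\cA$. Note that $|\Delta|,|\Delta'|\le2N$ and $|m|\le4AN$.
\end{definition}

\begin{lemma}\label{lem:det}
Every set $\cA$ with $|\cA|\ge AN^{-\eps/4}$ has a non-zero determinant.
\end{lemma}

\begin{proof}
Otherwise $(\Delta,\Delta')$ is always an integer multiple of $(a,a')/\gcd(a,a')$. Then
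\[
\cN(\cA)\ll N\sum_{a,a'\le A}\frac{\gcd(a,a')}{\max(a,a')}\le N\sum_{g\le A}\ \sum_{u,u'\le A/g}\frac1{\max(u,u')}\ll AN\log N.
\]
Lemma~\ref{lem:mean}, applied with $\eps/4$, contradicts \eqref{eq:standing}.
\end{proof}

\subsection{Diophantine estimates}
The next lemma says that good rational approximations to most of the numbers $\gamma a^d$ come from an approximation to $\gamma$.

\begin{lemma}\label{lem:chain}
Let $1\le d\le k$, $\gamma\in\R$ and $\eta>0$, with $AN\eta\ll N^{-\eps}$. Suppose that for all integers $a\in[1,A]$, with at most $AN^{-\eps/4}$ exceptions, there is an integer $m\in[1,4AN]$ such that $\|m\gamma a^d\|\le\eta$. Then there is an integer $q\in[1,4AN]$ such that $\|q\gamma\|\ll\eta A^{-d}$.
\end{lemma}

\begin{proof}
For each non-exceptional $a$, choose integers $m_a\in[1,4AN]$ and $u_a$ with $|m_a\gamma a^d-u_a|\le\eta$. Put $\xi_a=u_a/(m_aa^d)$.

Let $r=\lceil2k/\eps\rceil$ and $Y=A^{1/r}$, so that $Y^d\le N^{\eps/2}$. Let $\mathcal P$ be the set of primes in $(Y/2,Y]$. Suppose that $a=vp$ and $a'=vp'$ are non-exceptional, where $v$ is an integer and $p,p'\in\mathcal P$. The integer
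\[
u_am_{a'}p'^d-u_{a'}m_ap^d=m_ap^d(m_{a'}\gamma a'^d-u_{a'})-m_{a'}p'^d(m_a\gamma a^d-u_a)
\]
has absolute value at most $8AN\eta Y^d<1$. So it vanishes, which means that $\xi_a=\xi_{a'}$.

We have $|\mathcal P|^r\gg A(\log N)^{-r}$, and an integer is the product of at most $r!$ tuples in $\mathcal P^r$. Hence the product of a uniformly random tuple is exceptional with probability $o(1)$ as $N\to\infty$. Choose two tuples $(p_i)$ and $(p_i')$ independently. With probability $1-o(1)$, none of the $r+1$ numbers
\[
p_1'\cdots p_i'\,p_{i+1}\cdots p_r\qquad(0\le i\le r)
\]
is exceptional, and then $\xi$ takes the same value at all of them. We can therefore fix the first tuple, with product $a$, so that $\xi_{a'}=\xi_a$ for the products $a'$ of at least half of all tuples.

Write $\xi_a=u/q$ in lowest terms. Since $q\le4A^{d+1}N$, it has $O(\log N)$ prime factors, and $\log N=o(|\mathcal P|)$. So one of these products $a'$ is coprime to $q$. As $q$ divides $m_{a'}a'^d$, it divides $m_{a'}$. Thus $q\le4AN$ and, since $a'\ge2^{-r}A$,
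\[
|q\gamma-u|=q\,|\gamma-\xi_{a'}|\le\frac{q\eta}{m_{a'}a'^d}\ll\eta A^{-d}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:step}
Let $2\le j\le k$ and $Q=\h_{j+1}(P)$. If $QN^{3+\eps}\le H^{j+1}$, then $\h_j(P)\ll QAN$.
\end{proposition}

\begin{proof}
Let $q$ realise $\h_{j+1}(P)$, with $q=1$ if $j=k$, and put $\gamma=jq\alpha_j$. Let $l\in\{j-1,j\}$. In the formula
\[
q\,[P_{a,b}]_l=a^l\sum_{i\ge l}\binom il\,q\alpha_i\,b^{i-l},
\]
the terms with $i>j$ are within $O(QA^lN^{-l})=O(QH^{-l})$ of an integer. So every coincidence satisfies
\begin{gather*}
\|\gamma(a^j-a'^j)\|\ll QH^{-j},\\
\|\gamma(a^{j-1}b-a'^{j-1}b')+q\alpha_{j-1}(a^{j-1}-a'^{j-1})\|\ll QH^{1-j}.
\end{gather*}
For a pair \eqref{eq:pair}, subtraction gives $\|\gamma(a^{j-1}\Delta-a'^{j-1}\Delta')\|\ll QH^{1-j}$. The determinant of the pair satisfies
\[
a^{j-1}m=\Delta'(a^j-a'^j)-a'(a^{j-1}\Delta-a'^{j-1}\Delta').
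\]
Since $N=AH$, it follows that $\|m\gamma a^{j-1}\|\le\eta$, where $\eta=CQAH^{1-j}$ and $C$ depends only on $k$.

Now let $\cA$ be the set of $a\in[1,A]$ such that $\|m\gamma a^{j-1}\|>\eta$ for all integers $m\in[1,4AN]$. All its determinants vanish, so $|\cA|<AN^{-\eps/4}$ by Lemma~\ref{lem:det}. Moreover $AN\eta=CQN^3H^{-j-1}\ll N^{-\eps}$. Lemma~\ref{lem:chain}, with $d=j-1$, gives $q_1\le4AN$ such that
\[
\|q_1\gamma\|\ll\eta A^{1-j}\ll QAN\cdot N^{-j}.
\]
The denominator $jqq_1$ shows that $\h_j(P)\ll QAN$.
\end{proof}

\subsection{Reduction of the height}
Each use of Proposition~\ref{prop:step} loses a factor $AN$. The following proposition recovers the loss.

\begin{proposition}\label{prop:reduce}
Let $2\le j\le k$ and suppose that $\h_j(P)\le H^{j-1}N^{-\eps}$. Then $\h_j(P)\ll AN$. Moreover, if $q$ realises $\h_j(P)$ and has a prime factor $p>A$, then
\begin{equation}\label{eq:prime}
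\Big(\frac{W(P)}N\Big)^\kappa\ll\frac{N^\eps}{AN}\Big(1+\frac Np\Big).
\end{equation}
\end{proposition}

\begin{proof}
Put $Q=\h_j(P)$. With $r_i$ as in \eqref{eq:gcd}, write
\[
\sum_{i\ge j}\alpha_ix^i=\frac{R(x)}q+\beta(x),\qquad R(x)=\sum_{i\ge j}r_ix^i,\qquad|[\beta]_i|\le\frac Q{qN^i}.
\]
Let $\cA$ be the set of primes in $(A/2,A]$ which do not divide $q$. Since $q\le N^k$, we have $|\cA|\gg A/\log N$. For a coincidence $c=(a,b,a',b')$ and a polynomial $F$, put $E_cF=F_{a,b}-F_{a',b'}$.

Consider a pair \eqref{eq:pair}. The numbers $[E_cP]_l$ for $l\ge j$, and $[E_{\tilde c}P-E_cP]_l$ for $l\ge j-1$, do not involve $\alpha_0,\dots,\alpha_{j-1}$. Each is a multiple of $1/q$, coming from $R$, plus a term $O(QH^{-l}/q)=o(1/q)$, coming from $\beta$. Each is also within $2H^{-l}=o(1/q)$ of an integer. So the multiple of $1/q$ is an integer, and we obtain
\begin{equation}\label{eq:split}
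\begin{aligned}
q&\mid[E_cR]_l,&[E_c\beta]_l&\ll H^{-l}&&(l\ge j),\\
q&\mid[E_{\tilde c}R-E_cR]_l,\quad&[E_{\tilde c}\beta-E_c\beta]_l&\ll H^{-l}&&(l\ge j-1).
\end{aligned}
\end{equation}

Let $m$ be the determinant of the pair. Put $t=m/a$ and $y=y_0+a'h$, where $y_0=b'+a'\Delta/a$. Then $y+t=b'+\Delta'+a'h$. Hence, over any commutative ring in which $a$ is invertible,
\begin{equation}\label{eq:comm}
F^t(y)=\big(E_cF(h+\Delta/a)-E_cF(h)\big)-\big(E_{\tilde c}F(h)-E_cF(h)\big).
\end{equation}
The coefficient of $h^l$ in the first bracket is $\sum_{i>l}\binom il[E_cF]_i(\Delta/a)^{i-l}$.

First take $F=R$ over $\Z/q\Z$. By \eqref{eq:split}, the right side of \eqref{eq:comm} has degree at most $j-2$ in $h$. Since $a'$ is invertible, $R^t$ has degree at most $j-2$ modulo $q$. Lemma~\ref{lem:tri} gives $q\mid k!\,mr_i$ for $i\ge j$. By \eqref{eq:gcd},
\begin{equation}\label{eq:div}
q\mid k!\,m.
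\end{equation}

Next take $F=\beta$ over $\R$. Since $|\Delta/a|\le4H$, the coefficient of $h^l$ in \eqref{eq:comm} is $O(H^{-l})$ for $l\ge j-1$. Substitute $h=(y-y_0)/a'$. As $|y_0|\le5N$ and $a'H\ge N/2$, we get $[\beta^t]_l\ll N^{-l}$ for $l\ge j-1$. Since $|t|\le8N$, Lemma~\ref{lem:tri} gives $t[\beta]_i\ll N^{1-i}$ for $i\ge j$. Together with \eqref{eq:div}, this yields
\[
\|k!\,m\alpha_i\|\le k!\,|m[\beta]_i|\ll AN\cdot N^{-i}\qquad(j\le i\le k).
\]
By Lemma~\ref{lem:det} we can choose the pair so that $m\ne0$. Therefore $\h_j(P)\ll AN$.

Finally let $p>A$ be a prime factor of $q$. Let $i\ge j$ be the largest index with $p\nmid r_i$, which exists by \eqref{eq:gcd}. For every coincidence, \eqref{eq:split} gives
\[
0\equiv[E_cR]_i\equiv r_i(a^i-a'^i)\pmod p.
\]
So there are at most $k$ values of $a'$ for each $a$. If two coincidences have the same $a$, $a'$ and $b$, then $m=a\Delta'$. Since $p>A>k$, \eqref{eq:div} then gives $p\mid\Delta'$. Thus $\cN(\cA)\ll AN(1+N/p)$, and \eqref{eq:prime} follows from Lemma~\ref{lem:mean}.
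\end{proof}

\section{Bounds on Weyl sums}\label{sec:weyl}

In this section we prove Theorem~\ref{thm:weyl}. The bound \eqref{eq:A} needs one application of Proposition~\ref{prop:step}. The bound \eqref{eq:B} needs a descent to the coefficient of degree about $k/4$, followed by three differencing steps.

\subsection{The leading coefficient}

\begin{proof}[Proof of \eqref{eq:A}]
Put $D=(N/W(P))^\kappa$ and note that $\kappa\rho_k=2-\frac3{k+1}$. It suffices to show that
\[
D\le N^{2-\frac3{k+1}-3\eps}\qquad\text{implies}\qquad\h_k(P)\ll N^\eps D.
\]
If $D\le N$, then Lemmas \ref{lem:transl} and \ref{lem:major} give $\h_k(P)\le\h_1(P)\ll N^\eps(N/W(P))^k\le N^\eps D$.

If $D>N$, take $H=\lfloor N^{2-\eps}/D\rfloor$. Then $H\le N^{1-\eps}$ and $N^\eps D\le AN\le2N^\eps D$, so \eqref{eq:standing} holds. Also $H\ge\frac12N^{3/(k+1)+2\eps}$, so $H^{k+1}\ge N^{3+\eps}$. Proposition~\ref{prop:step} with $j=k$ gives $\h_k(P)\ll AN\ll N^\eps D$.
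\end{proof}

\subsection{The lower coefficients}
For $k\le102$ we have $\sigma_k=\frac1{k(k-1)}$, and \eqref{eq:B} follows from Lemmas \ref{lem:transl} and \ref{lem:major}. In the rest of this section we assume $k\ge103$, so that $\kappa\sigma_k=2-100/k$. We put
\[
J=\lfloor k/4\rfloor,\qquad L=N^{33/k},\qquad\eps_0=\frac1{10k}.
\]

\begin{lemma}\label{lem:diff}
Let $s\in\{0,1,2,3\}$ and $\mu=2^{4-s}/k^2$. Let $F$ be a real polynomial with $W(F)\gg N^{1-\mu}$. Suppose that there are positive integers $u_1,\dots,u_s\le N/L$ such that
\begin{equation}\label{eq:order}
\|u_1\cdots u_s[F]_i\|\ll(N/L)^sN^{-i}\qquad(J\le i\le k).
\end{equation}
Then $\h_2(F)\ll N$.
\end{lemma}

\begin{proof}
We use induction on $s$. Let $s=0$, so that $\|[F]_i\|\ll N^{-i}$ for $i\ge J$. Let $F_0$ be the part of $F$ of degree less than $J$. By partial summation, $W(F)\ll W(F_0)$. Since $16/k^2<1/((J-1)(J-2))$, Lemma~\ref{lem:transl} applies to $F_0$ in degree $J-1$. It gives $q\ll N$ with $\|q[F]_i\|\ll N^{1-i}$ for $2\le i<J$. The same bound holds for $i\ge J$, because $q\ll N$.

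Now let $s\ge1$, so that $\mu\le8/k^2$. Put $u=u_s$, and $F_\ell(x)=F(x+u\ell)-F(x)$ for $1\le\ell\le L$. We have $u\ell\le N$ and
\[
u_1\cdots u_{s-1}[F_\ell]_l=\sum_{i>l}\binom il\,\ell\,(u\ell)^{i-l-1}\,u_1\cdots u_s[F]_i.
\]
Hence $F_\ell$ satisfies \eqref{eq:order} with $s-1$ in place of $s$.

Let $K$ be an integer with $N^{3\mu}\le K\le L$. Van der Corput's inequality, with shifts by multiples of $u$, gives
\[
W(F)^2\ll\frac NK\Big(N+\sum_{1\le\ell<K}W(F_\ell)\Big).
\]
The first term and the terms with $\ell\le KN^{-3\mu}$ contribute $O(N^{2-3\mu})$. So there is $\ell\in(KN^{-3\mu},K)$ with $W(F_\ell)\gg N^{1-2\mu}$. By the induction hypothesis and Lemma~\ref{lem:major},
\[
\h_1(F_\ell)\ll Z,\qquad\text{where }Z=N^{16/k+\eps_0}.
\]
Let $q$ realise $\h_1(F_\ell)$, and put $v=q\ell$ and $\gamma_i=k!\,u[F]_i$. Lemma~\ref{lem:tri}, with $t=u\ell$, shows that
\[
KN^{-3\mu}<v\ll KZ,\qquad\|v\gamma_i\|\ll ZN^{1-i}\quad(2\le i\le k).
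\]

Let $v_0$ and $v_1$ be the integers so obtained for $K=\lceil N^{3\mu}\rceil$ and for $K=\lfloor L\rfloor$. Fix $i\ge2$, and let $\theta_0,\theta_1$ be the differences between $v_0\gamma_i,v_1\gamma_i$ and their nearest integers. Then $v_1\theta_0-v_0\theta_1$ is an integer of size $O(Z^2L/N)=o(1)$, so it is zero. Hence
\[
\|v_0\gamma_i\|=\frac{v_0}{v_1}\,|\theta_1|\ll\frac{Z^2N^{6\mu}}L\,N^{1-i}\le N^{1-i},
\]
because $2\eps_0+48/k^2<1/k$. Also $k!\,uv_0\ll ZN^{1+3\mu}/L\le N$. The denominator $k!\,uv_0$ shows that $\h_2(F)\ll N$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:B}]
By Lemma~\ref{lem:major}, it suffices to show that $W(P)\ge N^{1-\sigma_k}$ implies $\h_2(P)\ll N$. Take $H=\lceil L^2N^{\eps_0}\rceil$. Since $AN=N^2/H$, we have
\begin{equation}\label{eq:large}
\Big(\frac{W(P)}N\Big)^\kappa\ge N^{-2+100/k}\gg\frac{LN^{9\eps_0}}{AN}.
\end{equation}
Also $A\ge N^{1/3}$, so \eqref{eq:standing} holds with $\eps=\eps_0$. Since $J-1\ge k/5$, we have $H^{J-1}\ge N^{13}$.

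We claim that $\h_j(P)\ll AN$ for $J\le j\le k+1$. This is clear for $j=k+1$. If it holds for $j+1$, then Proposition~\ref{prop:step} gives $\h_j(P)\ll(AN)^2\le N^4$. Proposition~\ref{prop:reduce} then applies and gives the claim for $j$.

In particular $\h_J(P)\le(N/L)^2$. Let $q$ realise $\h_J(P)$. A prime factor $p>N/L$ of $q$ would exceed $A$, and \eqref{eq:prime} would contradict \eqref{eq:large}. So $q$ is a product of integers not exceeding $N/L$. In such a factorisation with the fewest factors, any two factors have product larger than $N/L$. Since $q\le(N/L)^2$, there are at most three of them. Thus $q=u_1u_2u_3$ with $1\le u_i\le N/L$, and $P$ satisfies \eqref{eq:order} with $s=3$. As $\sigma_k\le2/k^2$, Lemma~\ref{lem:diff} gives $\h_2(P)\ll N$.
\end{proof}

\section{Bounds on ergodic averages}\label{sec:erg}

In this section we deduce the remaining results of the introduction, and we show that the exponent $1/(\tau+1)$ is sharp.

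\subsection{Upper bounds}
Let $P$ have degree $d\in[1,k]$. Suppose that, for some $B\ge1$, we have $\|q\alpha_d\|\gg(qB)^{-\tau}$ for all $q\ge1$. We claim that
\begin{equation}\label{eq:mode}
W(P)\ll B\,N^{1-\delta(k,\tau)+\eps}.
\end{equation}
If $d=1$, then $W(P)\ll\min(N,B^\tau)\le BN^{1-1/\tau}$, which suffices. Let $d\ge2$ and let $q$ realise $\h_d(P)$. Then
\[
\h_d(P)^{\tau+1}\ge q^\tau N^d\|q\alpha_d\|\gg B^{-\tau}N^d,
\]
so $\h_1(P)\ge\h_d(P)\gg N^{d/(\tau+1)}/B$. Theorem~\ref{thm:weyl} in degree $d$ gives \eqref{eq:mode} with $\delta(d,\tau)$ in place of $\delta(k,\tau)$. The sequences $\rho_d$ and $\sigma_d$ are decreasing, so $\delta(d,\tau)\ge\delta(k,\tau)$. This proves \eqref{eq:mode}. Corollary~\ref{cor:weyl} is the case $d=k$, $B=1$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use the notation of Section~\ref{sec:nil}. The function
\[
F(s)=\int_0^1f\circ\phi^t(\Gamma\exp s)\,dt
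\]
on $\ab/\Lambda$ has zero average, and $\|F\|_{C^r}\ll\|f\|_{C^r}$. Every orbit meets the section within unit time. So there are $s\in\ab$ and an integer $0\le N\le T$ such that
\[
\int_0^Tf\circ\phi^t(x)\,dt=\sum_{\chi\in\Lambda^*\setminus\{0\}}\widehat F(\chi)\sum_{l=1}^Ne\big(\chi(\Phi^ls)\big)+O(\|f\|_{C^0}).
\]
By Lemma~\ref{lem:return} and \eqref{eq:mode}, the inner sum is $O(|\chi|\,T^{1-\delta(k,\tau)+\eps})$. Since $r>1+\frac12\dim\ab$, the Cauchy--Schwarz inequality and Parseval's identity give $\sum_\chi|\chi|\,|\widehat F(\chi)|\ll\|F\|_{C^r}$. The theorem follows.
\end{proof}

\subsection{A lower bound}
The following construction is of a standard type.

\begin{proposition}\label{prop:sharp}
Let $k\ge3$ and $\tau>k$. There are a $k$-step quasi-Abelian nilflow with $n=1$ and $\omega\in DC_1(\tau)$, a smooth function $f$ of zero average and a point $x$ such that
\[
\limsup_{T\to\infty}\ T^{\frac1{\tau+1}}\Big|\frac1T\int_0^Tf\circ\phi^t(x)\,dt\Big|>0.
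\]
\end{proposition}

\begin{proof}
Fix a prime $p>k$. Choose powers $q_j>1$ of $p^k$ with $q_j^{\tau+1}\le q_{j+1}<p^kq_j^{\tau+1}$, and put $\alpha=\sum_{j\ge1}1/q_j$. Then $\alpha=a_j/q_j+\theta_j$, where $p\nmid a_j$ and $1\le q_{j+1}\theta_j\le2$.

We check that $\alpha\in DC_1(\tau)$. Given a large $q$, let $j$ be the least index with $q\le q_{j+1}/(4q_j)$. Then $q\theta_j\le1/(2q_j)$, and $q\gg q_j^{\tau/(\tau+1)}$ by minimality. If $q_j\nmid q$, then $\|q\alpha\|\ge1/(2q_j)\gg q^{-\tau}$. If $q_j\mid q$, then $\|q\alpha\|=q\theta_j\gg q_j^{-\tau}\ge q^{-\tau}$.

By \cite[Lemma 4.4]{Va}, $\sum_{l=1}^{q_j}e(a_jl^k/q_j)=q_j^{1-1/k}$. Let $N=\lfloor(10\theta_j)^{-1/k}\rfloor\asymp q_j^{(\tau+1)/k}$. Partial summation gives
\[
\sum_{l=1}^Ne(\alpha l^k)=q_j^{-1/k}\int_0^Ne(\theta_jy^k)\,dy+O(q_j).
\]
The main term has modulus $\asymp q_j^{\tau/k}\asymp N^{1-1/(\tau+1)}$, and it dominates because $\tau>k$.

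The suspension of the map $(s_1,\dots,s_k)\mapsto(s_1+k!\,\alpha,\,s_2+s_1,\dots,s_k+s_{k-1})$ of $\T^k$ is a $k$-step quasi-Abelian nilflow with $\omega=k!\,\alpha\in DC_1(\tau)$. Along a suitable orbit, the last coordinate of the $l$-th iterate is $\alpha l^k$; see \cite[\S2]{FF14}. Take $f(s,t)=\varphi(t)e(s_k)$, where $\varphi\in C_c^\infty(0,1)$ has integral one. Its ergodic integrals along this orbit differ from the sums above by $O(1)$.
\end{proof}

\end{document}
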